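\documentclass[11pt]{amsart}
\usepackage{mathptmx,amssymb,amsmath,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\ul}[1]{\underline{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
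\DeclareMathOperator{\cd}{cd}

\title[Local cohomology of hypersurfaces]{Prescribed supports and undecidability for local cohomology modules of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every recursively enumerable set of positive integers can be read off from the support of a single local cohomology module of a hypersurface over $\ZZ$. Thus the support of a local cohomology module of a complete intersection can fail not only to be Zariski-closed, but even to be recursive. As an application, we prove that no algorithm decides the vanishing of local cohomology, or computes cohomological dimension, over local hypersurfaces of mixed characteristic, even for ideals generated by variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a noetherian commutative ring and let $I=(g_1,\dots,g_n)$ be an ideal. The local cohomology modules $H^j_I(R)$ are the cohomology modules of the \v{C}ech complex
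\[0\to R\to \bigoplus_i R_{g_i}\to\cdots\to R_{g_1\cdots g_n}\to 0,\]
and the largest $j$ with $H^j_I(R)\neq0$ is the cohomological dimension $\cd(I,R)$. These modules are rarely finitely generated, and Huneke's problem list \cite{Hu} asks when they vanish and which finiteness properties they retain.

For many regular rings the answers are satisfactory. The set of associated primes is finite for regular rings of prime characteristic \cite{HS}, for regular local or affine rings of equal characteristic $0$ \cite{Ly93}, and for smooth $\ZZ$-algebras \cite{BBLSZ}. For polynomial rings over $\FF_p$ or $\QQ$, vanishing can be decided by an algorithm \cite{Ly97,Wa,KZ}. Hypersurfaces, on the other hand, can have local cohomology modules with infinitely many associated primes \cite{Si,Ka02,SS}. This led to the question whether $\Supp(H^j_I(R))$ is at least Zariski-closed ({\it cf.} \cite{HKM}), which Bhatt and Ma \cite{BM} recently answered in the negative. Their work does not settle the following case ({\it cf.} \cite[Question~2]{Ho19} and \cite{CL}).

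\begin{question}\label{ques}
Let $R$ be a complete intersection and let $I$ be an ideal. Must $\Supp(H^j_I(R))$ be Zariski-closed? If not, how complicated can it be?
\end{question}

In prime characteristic the support is closed for hypersurfaces, by Hochster and N\'u\~nez-Betancourt \cite{HNB} and by Katzman and Zhang \cite{KZ}, and in codimension two, by Gintz and Zhang \cite{GZ}. These proofs use the Frobenius map to reduce the vanishing of the whole module to the vanishing of finitely many classes.

Our main result says that in mixed characteristic the support has no finite description from which membership could be decided, already in codimension one.

\begin{theorem}[=Theorem \ref{thm:main}]\label{intro:main}
Let $p$ be a prime number and let $\Sigma$ be a recursively enumerable set of positive integers. Then there are integers $j\le N$ and a polynomial $f\in(x_1,\dots,x_N)\,\ZZ[t,z,x_1,\dots,x_N]$ such that $R=\ZZ[t,z,x_1,\dots,x_N]/(f)$ is a domain of characteristic $0$ and, for every $n\geq 1$,
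\[(p,\ z-t^n,\ x_1,\dots,x_N)\in\Supp\big(H^j_{(x_1,\dots,x_j)}(R)\big)\iff n\in\Sigma .\]
\end{theorem}

If $\Sigma$ is infinite and omits some positive integer, this support is not closed, because infinitely many of the curves $z=t^n$ are dense in $\Spec(\FF_p[t,z])$. If $\Sigma$ is not recursive, we obtain much more.

\begin{corollary}[=Corollary \ref{cor:undecidable}]\label{intro:cor}
For each prime $p$ there are integers $j\le N$ with the following property. Let $S$ be the localization of $\ZZ[t,x_1,\dots,x_N]$ at $\frakm=(p,x_1,\dots,x_N)$ and let $I=(x_1,\dots,x_j)$. Then the set of polynomials $f\in\frakm$ with $H^j_I(S/(f))=0$ is not recursively enumerable. In particular, no algorithm computes $\cd(I,S/(f))$ from $f$.
\end{corollary}

So the vanishing of these modules admits no system of finite, mechanically checkable certificates. We do not settle Question \ref{ques} for rings that contain $\QQ$; see Remark \ref{rem:char0}.

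The proof combines three ingredients.

The first is the third local cohomology module supported at the minors of a generic $2\times3$ matrix. It vanishes in characteristic $p$ \cite{PS}. It does not vanish in characteristic $0$, as Hochster observed using the Reynolds operator; see \cite{LSW}. We use the fact that the $p$-adic denominators of this operator are unbounded but grow only logarithmically. This produces a module that distinguishes whether an element $s$ satisfies $s^e\in(p)$ for \emph{some} $e$. Proving nonvanishing by means of a linear functional is the method of solid algebras \cite{Ho94,Ro}.

The second is the blowup of the plane at nine points of a cubic, whose geometry goes back to Nagata \cite{Na}; see also \cite{Ha}. For two suitable parameters $\lambda,\mu$ of this surface, the complement of the cubic acquires a complete curve when $\mu$ is a power of $\lambda$. The first ingredient allows a top local cohomology module to detect this curve. The use of specializations at which a line bundle of degree $0$ becomes trivial also underlies the examples in \cite{BM}.

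The third is the negative solution of Hilbert's tenth problem \cite{Mat}. We define multiplication of exponents by divisibility in $\ZZ\times\ZZ$, a device taken from the work of Kim and Roush \cite{KR} and of Eisentr\"ager \cite{Ei}.

The article proceeds as follows. In \S\ref{sec:hyp} we transfer supports of top local cohomology modules to hypersurfaces. The determinantal algebra is treated in \S\ref{sec:det} and the surfaces in \S\ref{sec:surf}. In \S\ref{sec:detect} we put the two together, and in \S\ref{sec:supp} we prove Theorem \ref{intro:main}. The prime $p$ is fixed throughout.

\section{Top local cohomology and hypersurfaces}\label{sec:hyp}

For a sequence $\ul g=g_1,\dots,g_n$ in a ring $B$ and a $B$-module $M$, we write $H_{\ul g}(M)$ for $H^n_{(\ul g)}(M)$, the cokernel of the last map of the \v{C}ech complex. This functor is right exact, and
\begin{equation}\label{eq:top}
H_{\ul g}(M)\cong H_{\ul g}(B)\otimes_BM,\qquad H_{\ul g,\ul g'}(B\otimes_AB')\cong H_{\ul g}(B)\otimes_AH_{\ul g'}(B')
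\end{equation}
for $A$-algebras $B,B'$ and a sequence $\ul g'$ in $B'$.

We will also use the following observation. If $M$ is an $(\ul x)$-torsion module over a polynomial ring $A[\ul x]$ and $\frakq\in\Spec(A)$, then
\begin{equation}\label{eq:torsion}
M_{\frakq+(\ul x)}=M_{\frakq},
\end{equation}
where the right-hand side is the localization as an $A$-module. Indeed, an element outside $\frakq+(\ul x)$ acts on $M_\frakq$ as a unit plus a locally nilpotent element.

The second step in the proof of the next theorem is modeled on Katzman's description \cite{Ka06} of the support of the top graded local cohomology of a hypersurface.

\begin{theorem}\label{thm:transfer}
Let $A$ be a noetherian ring, let $B$ be a finitely generated $A$-algebra and let $\ul g=g_1,\dots,g_n\in B$. Then there are $j\le N$ and $f\in(\ul x)A[x_1,\dots,x_N]$ such that, for every $\frakq\in\Spec(A)$,
\[\frakq+(\ul x)\in\Supp\big(H^j_{(x_1,\dots,x_j)}(A[\ul x]/(f))\big)\iff H_{\ul g}(B)_\frakq\neq0 .\]
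If $A$ is factorial, then $f$ can be chosen to be a prime element.
\end{theorem}

\begin{proof}
Write $B=A[X_1,\dots,X_n,U_1,\dots,U_r]/(h_1,\dots,h_c)$ with $X_i\mapsto g_i$. Homogenize each $h_i$ with respect to the variables $\ul U$, using a new variable $X_0$, and call the result $h_i^*$. Set
\[\ul X=X_0,\dots,X_n,\qquad P=A[\ul X,\ul U],\qquad B^*=P/(\ul h^*),\qquad \frakp=\frakq+(\ul X,\ul U).\]

{\it Claim 1.} $H_{\ul X}(B^*)_\frakp=0$ if and only if $H_{\ul g}(B)_\frakq=0$.

The map $B^*\to B[X_0]$ with $U_i\mapsto X_0U_i$ becomes an isomorphism after inverting $X_0$. Hence $H_{\ul X}(B^*)$ is a quotient of $H_{\ul g}(B)[X_0^{\pm1}]$, which proves the `if' part. For the converse, note that
\[H_{\ul X}(B^*)\otimes_{B^*}B[X_0]\cong H_{\ul g}(B)\otimes_\ZZ\big(\ZZ[X_0^{\pm1}]/\ZZ[X_0]\big)\]
is $(\ul X,\ul U)$-torsion over $P$. By \eqref{eq:torsion}, its localization at $\frakp$ is a direct sum of copies of $H_{\ul g}(B)_\frakq$. This proves Claim 1.

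Now take new variables $\ul Y=Y_1,\dots,Y_c$, and set $f=\sum_iY_ih_i^*$ and $R=P[\ul Y]/(f)$.

{\it Claim 2.} $H_{\ul X,\ul Y}(R)_{\frakp+(\ul Y)}=0$ if and only if $H_{\ul X}(B^*)_\frakp=0$.

Grade $R$ by the degree in $\ul Y$. Then $H_{\ul Y}(R)=\bigoplus_{d\le-c}N_d$, where each $N_d$ is a finitely generated $P$-module and $N_{-c}\cong B^*$. After inverting $h_i^*$, the ideal $(\ul Y)R$ is generated by $c-1$ elements, so $H_{\ul Y}(R)$ becomes zero. Therefore each $N_d$ is killed by a power of $(\ul h^*)$. By \eqref{eq:top} and \eqref{eq:torsion},
\[H_{\ul X,\ul Y}(R)_{\frakp+(\ul Y)}\cong\bigoplus_dH_{\ul X}(P)_\frakp\otimes_PN_d .\]
The summand with $d=-c$ is $H_{\ul X}(B^*)_\frakp$. If it vanishes, then $H_{\ul X}(P)_\frakp=(\ul h^*)^kH_{\ul X}(P)_\frakp$ for all $k$, and all summands vanish. This proves Claim 2.

The first assertion follows, with $\ul x=\ul X,\ul Y,\ul U$ and $j=n+1+c$. For the second, enlarge the presentation of $B$ so that $h_1=U_1$ and $h_2=U_2$ are variables occurring in no other $h_i$. Then $f=Y_1U_1+(Y_2U_2+\cdots)$ has degree one in $U_1$, with coprime coefficients, and hence is irreducible.
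\end{proof}

\section{A determinantal algebra}\label{sec:det}

Let $\ul u=u_1,u_2,u_3$ and $\ul v=v_1,v_2,v_3$ be the rows of a generic $2\times3$ matrix, with minors
\[\Delta_1=u_2v_3-u_3v_2,\qquad\Delta_2=u_1v_3-u_3v_1,\qquad\Delta_3=u_1v_2-u_2v_1 .\]

\begin{defn}
For a ring $D$ and an element $s\in D$, set
\[D\langle s\rangle=D[\xi_1,\xi_2,\xi_3,\ul u,\ul v]/(\Delta_1-s\xi_1,\ \Delta_2-s\xi_2,\ \Delta_3-s\xi_3).\]
When $s$ is a variable, we write $\Theta$ for the module $H_{\ul\xi}(\ZZ[s]\langle s\rangle)$.
\end{defn}

By \eqref{eq:top}, every sequence $\ul g$ in $D$ satisfies
\begin{equation}\label{eq:theta}
H_{\ul g,\ul\xi}(D\langle s\rangle)\cong H_{\ul g}(D)\otimes_{\ZZ[s]}\Theta .
\end{equation}

\begin{prop}\label{prop:divisible}
For each $\theta\in\Theta$ and each $k\ge1$, we have $s^n\theta\in p^k\Theta$ for $n\gg0$.
\end{prop}

\begin{proof}
Inverting $s$ eliminates the $\xi_i$, so $(\Theta/p\Theta)_s\cong H^3_{(\ul\Delta)}(\FF_p[\ul u,\ul v])[s^{\pm1}]$. If $J$ is an ideal of a regular ring of characteristic $p$ whose quotient is Cohen--Macaulay of pure codimension $c$, then the local cohomology of the ring supported at $J$ vanishes in all degrees other than $c$ \cite[Proposition~III.4.1]{PS}. This applies to $(\ul\Delta)$ with $c=2$. Hence $\Theta/p\Theta$ is $s$-torsion, and by induction so is $\Theta/p^k\Theta$.
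\end{proof}

Let $\ell_n$ denote the least common multiple of $1,\dots,n+1$. The integrals in the next proof are classical; {\it cf.} \cite{Mai}.

\begin{lemma}\label{lem:reynolds}
There is a $\ZZ[\ul\Delta]$-linear map $\rho:\ZZ[\ul u,\ul v]\to\QQ[\ul\Delta]$ with $\rho(1)=1$ that kills the forms of odd degree and has the following property: if $h$ is a form of degree $2n$, then $\ell_n\rho(h)$ is a form of degree $n$ in $\ul\Delta$ with integer coefficients.
\end{lemma}

\begin{proof}
Let $\mathrm{SU}(2)$ act on the matrix by left multiplication, and let $\rho$ be the average with respect to the Haar probability measure. Then $\rho$ preserves degrees, is linear over the invariants, and takes values in $\CC[\ul u,\ul v]^{\mathrm{SL}_2}=\CC[\ul\Delta]$. In particular it kills the forms of odd degree.

Write the elements of $\mathrm{SU}(2)$ as $\left(\begin{smallmatrix}a&-\bar b\\ b&\bar a\end{smallmatrix}\right)$. If $h$ has degree $2n$, then $\rho(h)$ is a $\ZZ[\ul u,\ul v]$-linear combination of integrals of monomials $a^i\bar a^{i'}b^k\bar b^{k'}$ of degree $2n$. Such an integral is zero unless $i=i'$ and $k=k'$. In that case it equals $\int_0^1r^i(1-r)^k\,dr$, since $|a|^2$ is uniformly distributed on $[0,1]$. The integrand is an integer polynomial of degree $n$, so the integral lies in $\ell_n^{-1}\ZZ$.

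Thus $\ell_n\rho(h)\in\ZZ[\ul u,\ul v]\cap\CC[\ul\Delta]$. This intersection is $\ZZ[\ul\Delta]$, because setting $u_2=v_1=0$ sends distinct monomials in $\ul\Delta$ to distinct monomials in $\ul u,\ul v$, up to sign. The same substitution shows that the $\Delta_i$ are algebraically independent.
\end{proof}

\begin{prop}\label{prop:functional}
Let $D$ be a $\ZZ_{(p)}$-algebra without $p$-torsion, and let $s\in\sqrt{pD}$. Then there is a $D[\ul\xi]$-linear map $D\langle s\rangle\to D[\ul\xi]$ that sends $1$ to a power of $p$.
\end{prop}

\begin{proof}
We have $D\langle s\rangle=\ZZ[\ul u,\ul v]\otimes_{\ZZ[\ul\Delta]}D[\ul\xi]$, where $\Delta_i\mapsto s\xi_i$. So $\rho$ induces a $D[\ul\xi]$-linear map $D\langle s\rangle\to D[\ul\xi][1/p]$. It sends $1$ to $1$, and it sends each form of degree $2n$ in $\ZZ[\ul u,\ul v]$ into $(s^n/\ell_n)D[\ul\xi]$.

Choose $e$ with $s^e\in pD$. Then $s^n\in p^{\lfloor n/e\rfloor}D$, whereas the $p$-adic valuation of $\ell_n$ is at most $\log_p(n+1)$. Hence a single power of $p$ multiplies all the elements $s^n/\ell_n$ into $D$. Multiply the map by this power.
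\end{proof}

\section{Blowups of nine points on a nodal cubic}\label{sec:surf}

Consider the cubic $T_0T_1T_2=T_1^3-T_0^3$ in $\PP^2_\ZZ$. Its fibres are geometrically integral, with a node at $(0:0:1)$. The map $a\mapsto(a:a^2:a^3-1)$ identifies $\mathbb{G}_m$ with its smooth locus. Set
\[\delta=\prod_{i<k\le9}(a_i-a_k)\prod_{i<k\le8}(a_ia_ka_9-1),\qquad\Lambda_0=\ZZ[a_1^{\pm1},\dots,a_9^{\pm1}][1/\delta].\]
We will use the following coordinates on the torus $\mathbb{G}_m^9$:
\[\lambda=a_1a_2\cdots a_9,\qquad\mu=a_2/a_1,\qquad\ul c=(a_1,a_3,a_4,\dots,a_8).\]
Thus a homomorphism $\Lambda_0\to\Lambda$ is a choice of nine units $\lambda,\mu,\ul c$ of $\Lambda$ for which $\delta$ is a unit.

Let $X$ be the blowup of $\PP^2_{\Lambda_0}$ along the nine disjoint sections of the cubic given by $a_1,\dots,a_9$. Let $E_1,\dots,E_9$ be the exceptional divisors, let $L$ be the pullback of the line $T_2=0$, and let $F\sim3L-\sum E_i$ be the strict transform of the cubic. Set
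\[U=X\setminus F,\qquad\alpha=E_2-E_1 .\]
Base change is denoted by a subscript. On each fibre, $-F$ is a canonical divisor and
\[F^2=\alpha\cdot F=0,\qquad\alpha^2=-2,\qquad E_i\cdot F=1 .\]

For $D=dL-\sum m_iE_i$ with $D\cdot F=0$, put $\chi(D)=\prod a_i^{m_i}$. Over a local $\Lambda_0$-algebra, the line bundle $\cO_F(D)$ is trivial if and only if $\chi(D)=1$. Indeed, $\chi(D)$ is the ratio of the values of $\prod(a-a_i)^{m_i}/(a^3-1)^d$ at the two preimages $a=0,\infty$ of the node.

We say that elements $\lambda,\mu,\ul c$ of the multiplicative group of a field are \emph{general} if $\lambda$ has infinite order and the seven entries of $\ul c$ are multiplicatively independent modulo the subgroup generated by $\lambda$ and $\mu$.

\begin{lemma}\label{lem:curves}
Let $\kappa$ be an algebraically closed field and let $\lambda,\mu,\ul c$ be general in $\kappa^\times$.
\begin{enumerate}
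\item If $\mu\neq1$, then $\delta\ne0$.
\item If $\delta\neq0$, then each complete integral curve in $U_\kappa$ has class $r\alpha+bF$, where $r=\pm1$, $b\ge0$ and $\mu^r=\lambda^b$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the new coordinates,
\[\chi(D)=\lambda^{m_9}\,\mu^{m_2-m_9}\,a_1^{m_1+m_2-2m_9}\prod_{i=3}^8a_i^{m_i-m_9}.\]
Suppose that $D\cdot F=0$ and $\chi(D)=1$. Then $m_3=\dots=m_9=:b$ and $m_1+m_2=2b$. That is, $D\sim r\alpha+bF$ with $r=b-m_2$, and $\mu^r=\lambda^b$.

If $\delta=0$, then $\chi$ is trivial on one of the classes $E_i-E_k$ or $L-E_i-E_k-E_9$. Among these only $\pm\alpha$ lie in $\ZZ\alpha+\ZZ F$, and $\chi(\alpha)=\mu^{-1}$. This proves (1).

A complete integral curve $C\subset U_\kappa$ has $\cO_F(C)\cong\cO_F$, so its class is $r\alpha+bF$ as above. Adjunction gives $-2r^2=C^2\ge-2$, and $3b=C\cdot L\ge0$. If $r=0$, then $b\neq0$ and $\lambda^b=1$, which is excluded. This proves (2).
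\end{proof}

\begin{prop}\label{prop:kodaira}
Let $\Lambda$ be a noetherian local $\Lambda_0$-algebra, and let $\kappa$ be an algebraic closure of its residue field. Assume that $U_\kappa$ contains no complete curve. Then $H^1(U_\Lambda,\cO(D))=0$ for every $D=dL-\sum m_iE_i$ with $D\cdot F>0$.
\end{prop}

\begin{proof}
We first work on $X_\kappa$. Since $F$ is nef and $D\cdot F>0$, Serre duality gives $H^2(\cO(D+nF))=0$ for all $n$. The Euler characteristic of $D+nF$ tends to infinity with $n$, so some $D+n_0F$ is linearly equivalent to an effective divisor $D'$.

By assumption, every integral curve $C\neq F$ has $C\cdot F>0$. Only finitely many have $C\cdot D'<0$. Hence, for $n\gg0$, the divisor $D+nF$ has positive square and positive degree on every curve. By Nakai's criterion it is ample.

Kodaira vanishing holds for smooth projective surfaces in characteristic $0$, and in positive characteristic for those that lift to $W_2(\kappa)$ \cite[Corollaire~2.8]{DI}. A blowup of the plane at distinct points does lift. Since $D+nF\sim K_{X_\kappa}+(D+(n+1)F)$, we obtain $H^1(X_\kappa,\cO(D+nF))=0$ for $n\gg0$.

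By cohomology and base change, $H^1(X_\Lambda,\cO(D+nF))=0$ for $n\gg0$. The direct limit of these modules is $H^1(U_\Lambda,\cO(D))$.
\end{proof}

\begin{prop}\label{prop:curve}
Let $V$ be a discrete valuation ring that is a $\Lambda_0$-algebra. Assume that $\lambda,\mu,\ul c$ are general in the residue field and that $\mu=\lambda^n$ in $V$ for some $n\ge1$. Then $X_V$ contains a relative effective divisor $C\sim\alpha+nF$ with $C\subset U_V$ and $C\cong\PP^1_V$.
\end{prop}

\begin{proof}
On the closed fibre, neither $\alpha$ nor $-F-\alpha$ is linearly equivalent to an effective divisor, and $\alpha$ has Euler characteristic $0$. So $\cO(\alpha)$ has no cohomology there. For $0<i<n$ we have $\chi(\alpha+iF)=\lambda^{i-n}\ne1$ in the residue field. Thus $\cO_F(\alpha+iF)$ is a nontrivial line bundle of degree $0$ on an integral curve of arithmetic genus one, and it has no cohomology either. The exact sequences
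\[0\to\cO(\alpha+(i-1)F)\to\cO(\alpha+iF)\to\cO_F(\alpha+iF)\to0\]
show that $\cO(\alpha+(n-1)F)$ has no cohomology on the closed fibre, and hence none on $X_V$.

Since $\chi(\alpha+nF)=1$ in $V$, the bundle $\cO_{F_V}(\alpha+nF)$ has a nowhere vanishing section. By the sequence with $i=n$, this section lifts to $X_V$. The zero scheme $C$ of the lift is a relative effective divisor disjoint from $F_V$.

The elements $\lambda,\mu,\ul c$ are general in the fraction field of $V$ as well. By Lemma \ref{lem:curves}, each component of a geometric fibre of $C$ has class $r\alpha+bF$ with $r=\pm1$ and $b=nr\ge0$; that is, it has class $\alpha+nF$. So these fibres are integral, and they have arithmetic genus $0$ by adjunction. Finally, $E_1-E_3$ has degree one on $C$. Therefore $C\cong\PP^1_V$.
\end{proof}

\section{Detecting complete curves by local cohomology}\label{sec:detect}

Let $g_0,g_1\in H^0(X,\cO(L-E_9))$ define the pencil of lines through the ninth point. Since $\delta$ is a unit, no such line contains two of the other eight points. So the components of the geometric fibres of $X\to\PP^1_{\Lambda_0}$ have classes $L-E_9$, $L-E_9-E_i$ or $E_i$ with $i\le 8$. All of these have positive degree against $F$. Hence $F$ is relatively ample, and $U\to\PP^1_{\Lambda_0}$ is affine. In particular, $U$ is covered by the two affine open sets $U_{g_0}$ and $U_{g_1}$.

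Consider the sheaf of algebras $\cA=\bigoplus_D\cO_U(D)$, where $D$ runs over the lattice spanned by $L,E_1,\dots,E_9$. Let $e_i\in H^0(U,\cO(E_i))$ be the canonical section. Both rings $H^0(U,\cA)_{g_i}=H^0(U_{g_i},\cA)$ are finitely generated over $\Lambda_0$. So we can fix a finitely generated $\Lambda_0$-subalgebra $S_0\subseteq H^0(U,\cA)$ that contains $g_0,g_1,e_1,\dots,e_4$ and satisfies $(S_0)_{g_i}=H^0(U_{g_i},\cA)$ for $i=0,1$. With a new variable $\omega$, set
\[S=S_0[\omega],\qquad w=e_3e_4,\qquad\sigma=e_4\omega,\qquad\sigma'=e_3(e_1-e_2\omega).\]
For each $\Lambda_0$-algebra $\Lambda$, the \v{C}ech complex of the cover gives
\begin{equation}\label{eq:M}
H_{g_0,g_1}(S_\Lambda)\cong\bigoplus_D\bigoplus_{i\ge0}H^1(U_\Lambda,\cO(D))\,\omega^i .
\end{equation}

The point of the next lemma is that $k$ does not depend on $n$.

\begin{lemma}\label{lem:nocurve}
Let $\Lambda$ be a noetherian $\Lambda_0$-algebra and let $M=H_{g_0,g_1}(S_\Lambda)$.
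\begin{enumerate}
\item $wM=M$.
\item Assume that $\Lambda$ is as in Proposition \ref{prop:kodaira}. Then for each $\eta\in M$ there is a $k\geq 1$ such that
\[\eta\in\sigma^n(0:_Mw^k)+\sigma'^{\,n}(0:_Mw^k)\quad\text{for all }n\ge1.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $l=3,4$ and $k\ge1$, consider the exact sequence
\[0\to\cA\xrightarrow{e_l^k}\cA\to\cA|_{kE_l}\to0\]
on $U_\Lambda$. The scheme $E_l\cap U_\Lambda$ lies over a section of $\PP^1_\Lambda$, so it is affine. Hence $e_lM=M$, which proves (1).

The sequence also shows that $(0:_Me_l^k)$ is a quotient of $H^0(U_\Lambda,\cA|_{kE_l})[\omega]$. Since the exceptional divisors are disjoint, it follows that
\begin{equation}\label{eq:surj}
e_{l'}(0:_Me_l^k)=(0:_Me_l^k)\quad\text{for }l'\ne l,\ 1\le l'\le 4.
\end{equation}

To prove (2), give $\omega$ the degree $-\alpha$, so that $e_1-e_2\omega$ is homogeneous of degree $E_1$. By \eqref{eq:M}, we may assume that $\eta$ lies in a homogeneous component
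\[M_D=\bigoplus_{i\ge0}H^1(U_\Lambda,\cO(D+i\alpha))\,\omega^i .\]
Choose $k\ge1$ with $k>-D\cdot F$. Then $(D+i\alpha+kE_l)\cdot F>0$ for all $i$. By Proposition \ref{prop:kodaira}, both $e_3^k$ and $e_4^k$ kill $M_D$. We claim that $M_D$ is contained in
\[M'=\omega^n(0:_Me_3^k)+(e_1-e_2\omega)^n(0:_Me_4^k)\]
for every $n$. This suffices, because $M'=\sigma^n(0:_Me_3^k)+\sigma'^{\,n}(0:_Me_4^k)$ by \eqref{eq:surj}.

Let $\zeta\in H^1(U_\Lambda,\cO(D+i\alpha))$. If $i\ge n$, then $\zeta\omega^i\in\omega^n(0:_Me_3^k)$. For $i<n$ we use descending induction on $i$. By \eqref{eq:surj}, we can write $\zeta=e_1^n\zeta'$ with $\zeta'\in H^1(U_\Lambda,\cO(D+i\alpha-nE_1))$ and $e_4^k\zeta'=0$. The element $(e_1-e_2\omega)^n\zeta'\omega^i$ lies in $M'\cap M_D$, and it differs from $\zeta\omega^i$ by terms with higher powers of $\omega$. Hence $\zeta\omega^i\in M'$.
\end{proof}

From now on $V$ denotes the discrete valuation ring $\ZZ[t]_{(p)}$. Its residue field is $\FF_p(t)$.

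\begin{lemma}\label{lem:cover}
Let $\Lambda_0\to V$ be as in Proposition \ref{prop:curve}. Then there is a $V$-algebra homomorphism
\[S_V\to T=V[z_0,z_1][\omega]/(\omega^q-\tau),\]
for some power $q$ of $p$ and some $\tau\in V[z_0,z_1]$, with the following properties.
\begin{enumerate}
\item The images of $g_0,g_1$ lie in $V[z_0,z_1]$ and generate an ideal of this ring with radical $(z_0,z_1)$.
\item The image of $w$ is a form of positive degree in $V[z_0,z_1]$ that is nonzero modulo $p$.
\item The images of $\sigma$ and $\sigma'$ lie in $\sqrt{(w,p)T}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\cong\PP^1_V$ be the curve of Proposition \ref{prop:curve}. Identify the restrictions of $\cO(L)$ and of the $\cO(E_i)$ to $C$ with powers of $\cO(1)$. Restriction to $C$ then gives a homomorphism $(S_0)_V\to V[z_0,z_1]$. It sends a section of $\cO(D)$ to a form of degree $D\cdot C$, which we denote by the same letter.

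The forms $g_0,g_1$ have degree $2n$ and no common zero on $\PP^1_V$. This gives (1). The forms $e_3,e_4$ have degree $n\geq 1$ and no common zero, so neither vanishes modulo $p$. This gives (2).

Let $Z_3,Z_4\subset\PP^1_V$ be the disjoint zero schemes of $e_3,e_4$. Since $e_2$ has no zero on $Z_4$ and $(E_1-E_2)\cdot C=2$, the ratio $e_1/e_2$ is a section of $\cO(2)$ on $Z_4$. Let $q\ge n$ be a power of $p$. Since $H^1(\PP^1_V,\cO(2q-2n))=0$, there is a form $\tau$ of degree $2q$ that restricts to $0$ on $Z_3$ and to $(e_1/e_2)^q$ on $Z_4$. That is,
\[\tau\in(e_3)\qquad\text{and}\qquad e_1^q-e_2^q\tau\in(e_4).\]
Extend the homomorphism to $S_V\to T$ by $\omega\mapsto\omega$. Then $\sigma^q=e_4^q\tau\in wT$, and modulo $p$ we have $\sigma'^{\,q}\equiv e_3^q(e_1^q-e_2^q\tau)\in wT$. This gives (3).
\end{proof}

We now combine several copies of $S$ with the algebra of \S\ref{sec:det}.

\begin{defn}\label{defn:B}
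Let $\Lambda$ be a noetherian ring and let $\varphi_1,\dots,\varphi_m:\Lambda_0\to\Lambda$ be homomorphisms, where $m\geq 1$. Let $S_i$ and $U_i$ be the base changes of $S$ and $U$ along $\varphi_i$, and let $w_i,\sigma_i,\sigma_i'\in S_i$ be the images of $w,\sigma,\sigma'$. Set
\[\overline S=\frac{S_1\otimes_\Lambda\cdots\otimes_\Lambda S_m}{(w_1\cdots w_m-p)},\qquad s_i=\sigma_i\prod_{l\ne i}w_l,\qquad s_i'=\sigma_i'\prod_{l\neq i}w_l,\]
and
\[B=\overline S\langle s_1\rangle\langle s_1'\rangle\cdots\langle s_m\rangle\langle s_m'\rangle .\]
Let $\ul g$ be the sequence of length $8m$ in $B$ that consists of the $m$ copies of $g_0,g_1$ and the $2m$ copies of $\xi_1,\xi_2,\xi_3$.
\end{defn}

The ring $B$ is finitely generated over $\Lambda$. The formation of $B$ and of $H_{\ul g}(B)$ commutes with base change in $\Lambda$.

\begin{theorem}\label{thm:vanishing}
Let $\frakp\in\Spec(\Lambda)$. If, for at least one $i$, the geometric fibre of $U_i$ over $\frakp$ contains no complete curve, then $H_{\ul g}(B)_\frakp=0$.
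\end{theorem}

\begin{proof}
We may assume that $\Lambda$ is local with maximal ideal $\frakp$ and that $i=1$. Put $M_l=H_{g_0,g_1}(S_l)$ and
\[N=M_2\otimes_\Lambda\cdots\otimes_\Lambda M_m,\qquad \overline M=(M_1\otimes_\Lambda N)/(w_1\cdots w_m-p)(M_1\otimes_\Lambda N).\]
By \eqref{eq:top} and \eqref{eq:theta}, the module $H_{\ul g}(B)$ is obtained from $\overline M$ by tensoring with $2m$ copies of $\Theta$. It suffices to show that the two copies belonging to $s_1$ and $s_1'$ already give zero.

Consider an element $\eta\otimes\nu\otimes\theta\otimes\theta'$ with $\eta\in M_1$, $\nu\in N$ and $\theta,\theta'\in\Theta$. Choose $k$ for $\eta$ as in Lemma \ref{lem:nocurve}(2). Then choose $n$ such that $s^n\theta$ and $s^n\theta'$ lie in $p^k\Theta$, by Proposition \ref{prop:divisible}. By Lemma \ref{lem:nocurve} we can write
\[\eta=\sigma_1^n\eta_1+\sigma_1'^{\,n}\eta_2\quad\text{with}\quad w_1^k\eta_1=w_1^k\eta_2=0,\qquad\text{and}\qquad\nu=(w_2\cdots w_m)^n\nu_1 .\]
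Therefore
\[\eta\otimes\nu\otimes\theta\otimes\theta'=(\eta_1\otimes\nu_1)\otimes s^n\theta\otimes\theta'+(\eta_2\otimes\nu_1)\otimes\theta\otimes s^n\theta'.\]
In $\overline M$, both $\eta_1\otimes\nu_1$ and $\eta_2\otimes\nu_1$ are killed by $p^k=(w_1\cdots w_m)^k$. So both terms are zero.
\end{proof}

\begin{theorem}\label{thm:nonvanishing}
Let $\psi:\Lambda\to V$ be a homomorphism such that every $\psi\circ\varphi_i$ satisfies the assumptions of Proposition \ref{prop:curve}. Then $H_{\ul g}(B)\otimes_\Lambda V\neq0$.
\end{theorem}

\begin{proof}
We may assume that $\Lambda=V$. Let $S_i\to T_i$ be given by Lemma \ref{lem:cover}, and let $\ul z$ denote the $m$ copies of $z_0,z_1$. Set
\[Q=\frac{V[\ul z]}{(w_1\cdots w_m-p)},\qquad D=\frac{T_1\otimes_V\cdots\otimes_VT_m}{(w_1\cdots w_m-p)} .\]
Then $D$ is an $\overline S$-algebra, and it is a free $Q$-module with a basis containing $1$. By Lemma \ref{lem:cover}(2), the element $w_1\cdots w_m-p$ is nonzero modulo $p$. So $Q$ and $D$ have no $p$-torsion. By Lemma \ref{lem:cover}(3), all the elements $s_i,s_i'$ lie in $\sqrt{(w_1\cdots w_m,\,p)D}=\sqrt{pD}$.

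Let $\ul\xi$ now denote all $6m$ variables $\xi$. Take the tensor product over $D$ of the $2m$ maps given by Proposition \ref{prop:functional}, and compose it with the map induced by a $Q$-linear retraction $D\to Q$. The result is a $Q[\ul\xi]$-linear map
\[B\otimes_{\overline S}D\to Q[\ul\xi]\]
whose image $J$ is an ideal containing a power of $p$. The image of $\ul g$ in $B\otimes_{\overline S}D$ comes from $Q[\ul\xi]$. By right exactness, $H_{\ul g}(B)\otimes_{\overline S}D$ surjects onto $H_{\ul g}(J)$.

By Lemma \ref{lem:cover}(1) and (2), the radical of $(\ul g)Q[\ul\xi]$ is the maximal ideal $\frakm=(p,\ul z,\ul\xi)$. The ring $Q[\ul\xi]_\frakm$ has dimension $8m$. So does the module $J_\frakm$, since $J$ contains a nonzerodivisor. Grothendieck's nonvanishing theorem gives $H_{\ul g}(J)=H^{8m}_\frakm(J)\neq0$.
\end{proof}

\section{The support of $H^j_I(R)$}\label{sec:supp}

In this section we choose the homomorphisms $\varphi_i$ so as to encode a Diophantine equation, and we prove the results stated in the introduction.

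\begin{lemma}\label{lem:dioph}
Let $\Sigma$ be a recursively enumerable set of positive integers. There is a finite system of equations in unknowns $n_1,\dots,n_r$, consisting of equations $n_in_k=n_l$ and of one linear equation $b_0+\sum b_in_i=0$ with integer coefficients, such that
\begin{enumerate}
\item every solution in $\ZZ^r$ has $n_1\in\Sigma$, and
\item every element of $\Sigma$ is the first coordinate of a solution in positive integers.
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is a polynomial with integer coefficients whose set of integer zeros projects onto $\Sigma$ in the first coordinate. Replace each of the other unknowns by a difference of two new unknowns. The resulting equation has properties (1) and (2). Now introduce an unknown for each monomial of degree at least $2$ that divides a monomial of this equation, and define it by an equation $n_in_k=n_l$. The equation becomes linear, and both properties are preserved.
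\end{proof}

Set $A=\ZZ[t,z]$, and let $\frakq_n=(p,z-t^n)\in\Spec(A)$ for $n\ge1$.

\begin{theorem}\label{thm:prescribed}
Let $\Sigma$ be a recursively enumerable set of positive integers. There are a finitely generated $A$-algebra $B_0$ and a sequence $\ul g$ in $B_0$ such that $H_{\ul g}(B_0)_{\frakq_n}\ne0$ if and only if $n\in\Sigma$.
\end{theorem}

\begin{proof}
Fix a system as in Lemma \ref{lem:dioph}. Choose sixteen polynomials in $\ZZ[t]$, one of them $t$, whose reductions modulo $p$ are distinct, monic and irreducible. Call two of them $t_1=t$ and $t_2$, and arrange the others in two $7$-tuples $\ul c^{(1)},\ul c^{(2)}$. They are units of $V$, and they are multiplicatively independent in every field that is a $V$-algebra. We write $G$ for the group generated by $t_1$ and $t_2$.

Let $\Lambda'$ be the quotient of the Laurent polynomial ring over $V$ in $y_1,y_1',\dots,y_r,y_r'$ by the relation $t_1^{b_0}\prod y_i^{b_i}=1$. Consider the following pairs $(\lambda,\mu)$ of units of $\Lambda'$:
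\begin{align}
&(t_1,\,y_i),\quad(t_2,\,y_i'),\quad(t_1t_2,\,y_iy_i')&&\text{for }1\le i\le r,\label{eq:pairs1}\\
&(y_it_2,\,y_ly_k')&&\text{for each equation }n_in_k=n_l.\label{eq:pairs2}
\end{align}
Combine each pair with $\ul c^{(1)}$ and also with $\ul c^{(2)}$. Let $\Lambda$ be obtained from $\Lambda'$ by inverting the value of $\delta$ at each of the resulting triples $(\lambda,\mu,\ul c)$. These triples define homomorphisms $\varphi_1,\dots,\varphi_m:\Lambda_0\to\Lambda$.

Let $B$ and $\ul g$ be as in Definition \ref{defn:B}, and make $\Lambda$ an $A$-algebra by $z\mapsto y_1$. Let $B_0\subseteq B$ be the $A$-subalgebra generated by $\ul g$ and by a finite set of generators of $B$ over $V$. Since $V\subseteq A_{\frakq_n}$, we have $H_{\ul g}(B_0)_{\frakq_n}=H_{\ul g}(B)_{\frakq_n}$.

{\it Claim 1.} If $n\in\Sigma$, then $H_{\ul g}(B)_{\frakq_n}\ne0$.

Take a solution in positive integers with $n_1=n$. Define $\psi:\Lambda'\to V$ by $y_i\mapsto t_1^{n_i}$ and $y_i'\mapsto t_2^{n_i}$. Under $\psi$, each pair has $\lambda\in G\setminus\{1\}$, and $\mu$ is a positive power of $\lambda$. The exponent is $n_i$ in \eqref{eq:pairs1} and $n_k$ in \eqref{eq:pairs2}. All the triples are therefore general in $\FF_p(t)$, with $\mu\ne1$. By Lemma \ref{lem:curves}(1), the map $\psi$ extends to $\Lambda$.

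Theorem \ref{thm:nonvanishing} gives $H_{\ul g}(B)\otimes_\Lambda V\ne0$. Since $\psi(z)=t^n$, the elements of $A\setminus\frakq_n$ map to units of $V$. This proves Claim 1.

{\it Claim 2.} If $\frakp\in\Spec(\Lambda)$ and $H_{\ul g}(B)_\frakp\neq0$, then $z-t^{n'}\in\frakp$ for some $n'\in\Sigma$.

We work in an algebraic closure $\kappa$ of the residue field at $\frakp$. We first show that if one of our pairs has $\lambda\in G\setminus\{1\}$ in $\kappa$, then $\mu\in\lambda^{\ZZ}$.

At least one of $\ul c^{(1)},\ul c^{(2)}$ is independent modulo the group generated by $G$ and $\mu$. Otherwise, for $a=1,2$, a nontrivial monomial in $\ul c^{(a)}$ would lie in $\mu^{d_a}G$ for some $d_a$, necessarily nonzero. Eliminating $\mu$ would give a multiplicative relation among the sixteen polynomials. So one of the two triples attached to the pair is general. By Theorem \ref{thm:vanishing}, the corresponding surface $U_\kappa$ contains a complete curve. Lemma \ref{lem:curves}(2) now shows that $\mu\in\lambda^\ZZ$.

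Apply this to the pairs \eqref{eq:pairs1}. The first two give $y_i\in t_1^\ZZ$ and $y_i'\in t_2^\ZZ$, and the third shows that the exponents agree. Thus $y_i=t_1^{n_i}$ and $y_i'=t_2^{n_i}$ for integers $n_i$.

It follows that the pairs \eqref{eq:pairs2} also have $\lambda\in G\setminus\{1\}$. Hence $t_1^{n_l}t_2^{n_k}$ is a power of $t_1^{n_i}t_2$, which means that $n_in_k=n_l$. The defining relation of $\Lambda'$ gives the linear equation. By Lemma \ref{lem:dioph}(1) we have $n_1\in\Sigma$, and $z=y_1=t^{n_1}$ in $\kappa$. This proves Claim 2.

Finally, suppose that $H_{\ul g}(B)_{\frakq_n}\neq0$. Then $H_{\ul g}(B)_\frakp\neq0$ for a prime $\frakp$ of $\Lambda$ whose contraction to $A$ lies in $\frakq_n$. By Claim 2, we have $z-t^{n'}\in\frakq_n$ for some $n'\in\Sigma$. This forces $n=n'$.
\end{proof}

Applying Theorem \ref{thm:transfer} to the factorial ring $A$ and the algebra $B_0$ gives our main result. The hypersurface has characteristic $0$ because it maps onto $A$.

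\begin{theorem}\label{thm:main}
Let $p$ be a prime number and let $\Sigma$ be a recursively enumerable set of positive integers. Then there are integers $j\le N$ and a polynomial $f\in(x_1,\dots,x_N)\,\ZZ[t,z,x_1,\dots,x_N]$ such that $R=\ZZ[t,z,x_1,\dots,x_N]/(f)$ is a domain of characteristic $0$ and, for every $n\ge1$,
\[(p,\ z-t^n,\ x_1,\dots,x_N)\in\Supp\big(H^j_{(x_1,\dots,x_j)}(R)\big)\iff n\in\Sigma .\]
\end{theorem}

\begin{corollary}\label{cor:undecidable}
For each prime $p$ there are integers $j\le N$ with the following property. Let $S$ be the localization of $\ZZ[t,x_1,\dots,x_N]$ at $\frakm=(p,x_1,\dots,x_N)$ and let $I=(x_1,\dots,x_j)$. Then the set of polynomials $f\in\frakm$ with $H^j_I(S/(f))=0$ is not recursively enumerable. In particular, no algorithm computes $\cd(I,S/(f))$ from $f$. The same holds with $S$ replaced by its completion.
\end{corollary}

\begin{proof}
Choose a recursively enumerable set $\Sigma$ whose complement is not recursively enumerable. Let $f(t,z,x_1,\dots,x_{N-1})$ and $j$ be given by Theorem \ref{thm:main}, and set
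\[f_n=f(t,\ t^n+x_N,\ x_1,\dots,x_{N-1}).\]
The polynomial $f_n$ is computable from $n$, and $H^j_I(S/(f_n))=0$ if and only if $n\notin\Sigma$. Since $I$ has $j$ generators, this vanishing is equivalent to $\cd(I,S/(f_n))<j$. Completion is faithfully flat, so it does not affect vanishing.
\end{proof}

\begin{remark}\label{rem:char0}
Mixed characteristic is essential to the argument. Propositions \ref{prop:divisible} and \ref{prop:functional} hold simultaneously because the integers $\ell_n$ have unbounded but sublinear $p$-adic valuation. In prime characteristic, the analogue of Theorem \ref{thm:main} is false by \cite{HNB,KZ}. For complete intersections that contain $\QQ$ we know no substitute for \S\ref{sec:det}, and Question \ref{ques} remains open for them, even for hypersurfaces.
\end{remark}

\end{document}
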